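# Perfect sampling from smooth strongly log-concave distributions with $\tilde O(\kappa d^{1/3})$ queries

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a distribution $\pi$ on $\mathbb R^d$ with density proportional to $e^{-U}$, for a potential $U$ that is $m$-strongly convex and has an $L$-Lipschitz gradient, and put $\kappa=L/m$. In terms of asymptotic variance, the Metropolis-adjusted Langevin algorithm with a randomized step size is known to yield the equivalent of one independent draw per $\kappa\sqrt d$ evaluations of $U$ and $\nabla U$, up to logarithmic factors. We show that independent draws with no error at all can be had for less. We construct an algorithm whose output has law exactly $\pi$ and whose expected number of evaluations is at most of order
$$\kappa\,d^{1/3}(1+\log d+\log\kappa)^3 .$$
The expected arithmetic work is $d$ times this bound. No warm start, normalizing constant or higher derivative is needed. The proof extends Fill's perfect sampling algorithm to an unadjusted Hamiltonian integrator, which forgets its starting point but does not preserve the target. This settles nearly Gaussian targets. General targets are then handled by coupling a Gibbs sampler to a stationary copy of itself that almost never has to be computed.

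## 1 Introduction

A Markov chain Monte Carlo (MCMC) estimate differs from an average of independent draws in two ways. The chain does not start from the target, and successive states are correlated. Quantitative convergence theory bounds the price of both defects.

For a target $\pi\propto e^{-U}$ on $\mathbb R^d$ with $m$-strongly convex $U$ and $L$-Lipschitz $\nabla U$, the standard benchmark is the Metropolis-adjusted Langevin algorithm (MALA). Write $\kappa=L/m$ and
$$p_\star=1+\log d+\log\kappa .$$
Wu, Schmidler and Chen (2022) showed that the minimax mixing time of MALA from a warm start is $\kappa\sqrt d$, up to logarithms. Qin (2026) showed that a uniformly randomized step size gives a spectral gap of order at least $(\kappa\sqrt{d\,p_\star})^{-1}$. As a result, every square-integrable function has asymptotic variance at most a multiple of $\kappa\sqrt{d\,p_\star}$ times its variance under independent sampling.

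This raises the question of what independent sampling itself costs. An algorithm that stops almost surely and returns a point with law exactly $\pi$ is called a *perfect sampler*. Repeating it removes burn-in, bias and autocorrelation at once. Perfect samplers have been studied intensively since Propp and Wilson (1996), but useful guarantees in high-dimensional continuous spaces are scarce. Rejection sampling from a Gaussian, for instance, may need $\kappa^{d/2}$ proposals.

Our main result, Theorem 2.1, is a perfect sampler for the whole class, with expected cost at most a multiple of
$$\kappa\,d^{1/3}p_\star^3 .$$
Up to logarithms, an exact draw from a cold start is therefore cheaper by a factor $d^{1/6}$ than the worst-case mixing time of MALA from a warm start. The variance per evaluation improves on Qin's bound by the same factor (Corollary 2.2).

The proof has three ideas.

The first concerns targets close to a standard Gaussian. With its noise held fixed, unadjusted Hamiltonian Monte Carlo contracts distances. Suitable first and last moves make it a constant function of the starting point. Run this map backward and weight the result by the exponential of the energy error. The weighted law is then *exactly* proportional to the target, wherever the backward run began. We use a randomized integrator with step size $h$ whose energy error is essentially a martingale, with about $1/h$ increments of size $h^2\sqrt d$. The weights are thus typically of order one when $h\approx d^{-1/3}$.

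The weights are unbounded, however, and truncating them destroys exactness. The second idea restores the truncated part. We sample it by importance sampling, using exact draws from the target as an input. This is needed so rarely that the algorithm can obtain those draws by calling itself.

The third idea gives linear dependence on $\kappa$. The proximal sampler is a Gibbs sampler whose conditional laws are nearly Gaussian, so its transitions can now be simulated exactly. We couple it to a hidden stationary chain and always return the final state of the hidden chain. An inexpensive certificate almost always shows that this state equals a rounding of the visible state. The hidden chain is computed only when the certificate fails.

### Relation to existing work

Coupling from the past (Propp and Wilson, 1996) was extended to continuous spaces by Murdoch and Green (1998). Running a chain backward and imputing its noise is due to Fill (1998); see also Fill, Machida, Murdoch and Rosenthal (2000). We take the initial independence move from Murdoch (2000), and the random grid is a simple case of the multishift coupler of Wilson (2000). Leigh and Northrop (2022) combine Hamiltonian contraction with rounding and study the result empirically. Bernoulli factories were used for perfect sampling by Flegal and Herbei (2012) and Lee, Doucet and Łatuszyński (2014). Göbel, Liu, Manurangsi and Pappik (2024) turn rapid mixing into perfect sampling on finite spaces, through an expensive correction that is rarely executed. For the present class, Ou and Wang (2026) give an exact sampler with cost $O(\log(1+\kappa))$ in each fixed dimension. We know of no published perfect sampler for this class whose query count is sublinear in $d$.

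Much more is known when an error is allowed. The proximal sampler was analyzed by Lee, Shen and Tian (2021) and Chen, Chewi, Salim and Wibisono (2022). Its standard exact implementation leads to a factor $d$. Fan, Yuan and Chen (2023) and Altschuler and Chewi (2024) reduced this to $\sqrt d$ by approximate implementations. Chen, Chewi, Rakhlin and Zhang (2026) obtain $\kappa^{2/3}d^{1/3}$. Chen, Chewi, Lu and Zhang (2026a,b) obtain the dimension factors $d^{1/4}$ and $d^{1/5}$. OpenAI (2026) obtains $d^{o(1)}$ queries for well-conditioned targets, with constant error and unrestricted computation. Under additional smoothness, Metropolis-adjusted Hamiltonian and kinetic methods reach $d^{1/4}$ (Chen, Gatmiry and Jiang, 2023; Oberdörster, 2026). Several of these exponents are smaller than ours, but all of these guarantees leave a positive error.

Our integrator combines two known devices. One is evaluating the force at a random time (Shen and Lee, 2019; Bou-Rabee and Marsden, 2025). The other is a harmonic half-turn around a fixed auxiliary point, as in the proximal bouncy particle sampler of Chen, Chewi, Lu and Zhang (2026a). Contraction of Hamiltonian trajectories with a common velocity goes back to Mangoubi and Smith (2017). Treating the Metropolis uniform as part of the state follows Neal (2020).

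### Organization

Section 2 states the results. Section 3 presents the ingredients, and Section 4 assembles them. The longer proofs are in the Appendices.

### Generative AI disclosure

This article was written by an AI system. The proofs have not been checked in a proof assistant, and no numerical experiments were run.

## 2 Setup and Main Results

Unless stated otherwise, $U:\mathbb R^d\to\mathbb R$ is continuously differentiable and, for known constants $0<m\le L$,
$$U-\tfrac m2\|\cdot\|^2\ \text{ is convex},\qquad \nabla U\ \text{ is $L$-Lipschitz}.\tag{2.1}$$
The letters $c,C$ denote positive universal constants that may change from line to line.

A *query* at $x$ returns $U(x)$ and $\nabla U(x)$. We use the customary model of exact simulation (Devroye, 1986). An algorithm may draw independent uniform variables and perform exact real arithmetic, including comparisons, integer parts and elementary functions. Its *cost* is the number of queries plus $1/d$ times the number of other operations.

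We assume that a point $x_{\rm in}$ with $\|\nabla U(x_{\rm in})\|\le\sqrt L$ is given. A gradient descent step of size $1/L$ multiplies the gradient norm by at most $1-1/\kappa$. Such a point is therefore reached from any $x$ at cost $O(1+\kappa\log^+(\|\nabla U(x)\|/\sqrt L))$.

**Theorem 2.1.** *There is an algorithm that, for every $U$ satisfying (2.1), stops almost surely and returns a point with law exactly $\pi$. Its expected cost is at most $C\kappa\,d^{1/3}p_\star^3$.*

We do not claim that the exponents are optimal, and the constants in our proof are large.

**Corollary 2.2.** *Let $\bar f_n$ be the average of $f\in L^2(\pi)$ over $n$ independent runs. Then $\bar f_n$ is unbiased and has variance $\operatorname{Var}_\pi(f)/n$. If $n(T)$ is the number of runs completed within total cost $T$, then, as $T\to\infty$,*
$$\sqrt T\Big(\bar f_{n(T)}-\int f\,d\pi\Big)\xrightarrow{\ d\ }N\big(0,\ \bar c\operatorname{Var}_\pi(f)\big),\qquad \bar c\le C\kappa\,d^{1/3}p_\star^3 .$$

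*Proof.* The outputs are independent with law $\pi$. If $\bar c$ is the expected cost of one run, then $n(T)/T\to1/\bar c$ almost surely. Anscombe's theorem gives the limit. ∎

The dimension dependence comes from the following special case.

**Theorem 2.3.** *There is a universal $\lambda\in(0,1/4]$ with the following property. Suppose that $V(x)=\frac12\|x\|^2+V_0(x)$, that $\nabla V_0$ is $\lambda$-Lipschitz, and that $\|\nabla V(0)\|\le1$. Then $\nu\propto e^{-V}$ can be sampled exactly at expected cost at most $Cd^{1/3}\log^2(ed)$.*

To apply this theorem, rescale space so that $L=\lambda$, and put
$$V_y(x)=U(x)+\tfrac12\|x-y\|^2,\qquad \nu_y\propto e^{-V_y}.\tag{2.2}$$
The iteration $z\mapsto y-\nabla U(z)$ multiplies $\|\nabla V_y(z)\|$ by at most $\lambda$. Start it at $z=y$, and let $z(y)$ be the first iterate with $\|\nabla V_y(z)\|\le1$. Theorem 2.3 applies to $V_y(z(y)+\cdot)$. Hence $\nu_y$ can be sampled exactly at expected cost at most
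$$C\big[d^{1/3}\log^2(ed)+\log(2+\|\nabla U(y)\|)\big].\tag{2.3}$$
The *proximal sampler* moves from $x$ to a draw from $\nu_{x+Z}$, where $Z\sim N(0,I_d)$. It is the marginal chain of a two-block Gibbs sampler, so it is $\pi$-reversible and positive semidefinite.

Convexity of $U$ was not used for (2.3). This gives a counterpart of Qin's theorem for nonconvex potentials.

**Corollary 2.4.** *In place of (2.1), assume that $\nabla U$ is $L$-Lipschitz and that $m\operatorname{Var}_\pi(f)\le\int\|\nabla f\|^2d\pi$ for all smooth $f$, where $0<m\le L$. Then there is a $\pi$-reversible, positive semidefinite kernel with spectral gap at least $c/\kappa$. At stationarity, one exact transition has expected cost at most $Cd^{1/3}\log^2(ed)$.*

*Proof.* Rescale so that $L=\lambda$, and take the proximal sampler. Under the Poincaré inequality, each step multiplies the $\chi^2$-divergence from $\pi$ by at most $(1+m)^{-2}$ (Chen, Chewi, Salim and Wibisono, 2022). The gap is thus at least $m/(1+m)$, where $m=\lambda/\kappa$. Integration by parts gives $\int\|\nabla U\|^2d\pi\le Ld$, so (2.3) gives the cost. ∎

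## 3 Ingredients of the Proof of Theorem 2.1

### 3.1 Trials and recursion

A *trial* is a randomized procedure that either returns a point or fails. Its *law* is the sub-probability measure describing the returned point. An *$r$-coin* is a procedure that returns one with probability $r$, and zero otherwise. A *$\nu$-oracle* returns an independent exact draw from $\nu$ at no cost.

**Lemma 3.1.** *Suppose that an algorithm with a $\nu$-oracle returns a point with law $\nu$, has expected cost at most $Q$, and makes at most $1/2$ oracle calls in expectation. Replace each oracle call by an independent recursive call. The resulting algorithm stops almost surely, returns a point with law $\nu$, and has expected cost at most $2Q$.*

*Proof.* Consider the version that recurses to depth $k-1$ and uses the oracle at depth $k$. By induction on $k$, its output has law $\nu$. Whether a call is made is independent of the randomness inside that call. Hence the expected number of calls at depth $j\le k$ is at most $2^{-j}$, and the expected cost is at most $2Q$. This version agrees with the fully recursive one except with probability $2^{-k}$. Let $k\to\infty$, using Fatou's lemma for the cost. ∎

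We also use one case of the linear Bernoulli factory of Huber (2016).

> **(F)** Given an $r$-coin with unknown $r\le1/4$, one can flip a $2r$-coin. The expected number of flips of the given coin, and of other operations, is at most $C$.

### 3.2 Three elementary moves

**The Metropolis involution.** Let $\varpi$ be a positive probability density, let $\iota$ be a volume-preserving involution, and put $a(z)=\varpi(\iota z)/\varpi(z)$. For $u\in(0,1)$, define
$$\mathcal M(z,u)=\begin{cases}(\iota z,\ u/a(z)),&u<a(z)\quad\text{(acceptance)},\\ (z,\ 1+a(z)-u),&u\ge a(z)\quad\text{(rejection)}.\end{cases}$$
Bijections and identities between maps are understood up to null sets.

**Lemma 3.2.** *The map $\mathcal M$ is an involution that preserves $\varpi\otimes\operatorname{Unif}(0,1)$ and the acceptance region. If $(z^*,u^*)=\mathcal M(z,u)$, then*
$$|\log u^*-\log a(z^*)|\ge(1-u)/2.\tag{3.1}$$

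*Proof.* On acceptance, $a(z^*)=1/a(z)$, so $u^*/a(z^*)=u<1$. A second application therefore accepts and returns $(z,u)$. The Jacobian $1/a(z)$ cancels the density ratio. On rejection, $u$ is reflected within $[a(z),1]$, and $u^*/a(z)\ge2-u$. Finally, both $|\log u|$ and $\log(2-u)$ are at least $(1-u)/2$. ∎

**Confinement.** Let $W$ be $\mu$-strongly convex with $\mu\le1$, let $\nabla W$ be 2-Lipschitz, and suppose that $\|\nabla W(z)\|\le1$. Draw $G\sim N(0,I_d)$ and put $\xi=z+\sqrt{2/\mu}\,G$. Apply $\mathcal M$ to the pair $(x,\xi)$. Here $\iota$ swaps the entries, and $\varpi$ is the product of the density proportional to $e^{-W}$ and the density of $\xi$. Call the new first entry $x^+$.

**Lemma 3.3.** *For every $x$, we have $\|x^+-z\|\le C(1+\|G\|)/\mu$.*

*Proof.* Take $z=0$ and put $\psi(x)=W(x)-W(0)-\mu\|x\|^2/4$. The acceptance ratio is $e^{\psi(x)-\psi(\xi)}$, so $\psi(x^+)\le\psi(\xi)$ in either case. Hence $\mu\|x^+\|^2/4-\|x^+\|\le\|\xi\|+\|\xi\|^2$. ∎

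**Rounding.** Let $r$ be uniform on the cube $I_s=[-s/2,s/2)^d$. The translates of $I_s$ centered at the points of $r+s\mathbb Z^d$ are called *cells*. Let $x^+$ be the center of the cell containing $x$. For fixed $x$, the difference $x-x^+$ is uniform on $I_s$. Thus $x^+$ is a symmetric proposal, and $x$ lies within distance $t$ of the boundary of its cell with probability at most $2dt/s$. The map $(x,r)\mapsto(x^+,x-x^+)$ is a volume-preserving bijection of $\mathbb R^d\times I_s$.

### 3.3 Exact sampling from a map that is not invariant

Let $\nu$ be a distribution on $\mathbb R^d$, let $(\Omega,\rho)$ be a probability space, and put $\Pi=\nu\otimes\rho$. A *coalescing scheme with parameters $(Q,Q',\delta)$* consists of a bijection $\Psi$ of $\mathbb R^d\times\Omega$, a real function $\Delta$ on that space, an event $\mathcal C\subseteq\Omega$ and a map $F:\Omega\to\mathbb R^d$ with the following properties.

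- **(S1)** The image of $\Pi$ under $\Psi^{-1}$ is $e^{-\Delta}\Pi$.
- **(S2)** We have $\rho(\mathcal C)\ge0.98$. For every $x$ and every $\omega\in\mathcal C$, the first entry of $\Psi(x,\omega)$ is $F(\omega)$.
- **(S3)** We have $\int\mathbf 1_{\mathcal C}\,e^{\Delta}\,d\Pi\le3$.
- **(S4)** Sampling $\rho$, and evaluating any of $\Psi,\Psi^{-1},\Delta,F,\mathbf 1_{\mathcal C}$, each cost at most $Q$, where $Q\ge1$.
- **(S5)** There is a trial with law $\delta^{-1}\mathbf 1_{\mathcal C}\mathbf 1_{\{\Delta>1\}}\Pi$. It has expected cost at most $Q'$ and calls a $\nu$-oracle at most once.

Fill's algorithm corresponds to $\Delta=0$. Condition (S5) says that large weights are rare and can be produced on demand.

**Theorem 3.4.** *There is a universal $\delta_0>0$ such that a coalescing scheme with $\delta\le\delta_0$ yields an exact sampler for $\nu$. This sampler uses no oracle and has expected cost at most $C(Q+\delta Q')$.*

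**Proposition 3.5.** *If $\lambda$ is a sufficiently small universal constant, then every $\nu$ as in Theorem 2.3 has a coalescing scheme with $Q\le Cd^{1/3}\log^2(ed)$, $\delta\le\delta_0$ and $\delta Q'\le1$.*

These two statements are proved in Appendices A and B. Together they give Theorem 2.3.

### 3.4 Leapfrog trajectories for the conditional laws

From now on we translate and rescale so that
$$L=\lambda,\qquad m=\lambda/\kappa,\qquad\|\nabla U(0)\|\le1 .$$
The potential $V_y$ in (2.2) is $(1+m)$-strongly convex with a 2-Lipschitz gradient. Its minimizer $o(y)$ satisfies $\|o(y)\|\le\|y\|+1$.

For an integer $J\ge1$, let $\iota_y$ perform $J$ leapfrog steps for $V_y$, each of size $\sqrt m/(4J)$, and then negate the velocity. It is a volume-preserving involution of $\mathbb R^{2d}$. Write $\iota_y(x,v)=(\Phi_y(x,v),\Gamma_y(x,v))$. Let $\Delta_y(x,v)$ be the resulting change in $V_y(x)+\|v\|^2/2$. Put $\varrho=1-m/4$.

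**Lemma 3.6.** *The following hold for all $x,x',y,y',v$.*

1. *With $\ell=\varrho\|y-y'\|$,*
$$\big(\|\Phi_y(x,v)-\Phi_{y'}(x',v)\|-\ell\big)_+\le(1-m/32)\big(\|x-x'\|-\ell\big)_+ .$$
2. *We have $\|\Phi_y(x,v)-o(y)\|\le\|x-o(y)\|+\|v\|$ and $\|\Gamma_y(x,v)\|\le C(\|x-o(y)\|+\|v\|)$.*
3. *If all five vectors have norm at most $R$, where $R\ge1$, then*
$$|\Delta_y(x,v)|\le CR^2/J,\qquad|\Delta_y(x,v)-\Delta_{y'}(x',v)|\le CR\big(\|x-x'\|+\|y-y'\|\big).$$

The proof is in Appendix C. We write $\mathcal M_y$ for the Metropolis involution built from $\iota_y$ and $\nu_y\otimes N(0,I_d)$. It acts on triples $(x,v,u)$, and its acceptance ratio is $e^{-\Delta_y}$.

## 4 Proof of the Main Theorem

Let $A\ge2$ be a large universal constant, and set
$$J=\lceil e^{Ap_\star}\rceil,\qquad\varepsilon=1/J,\qquad n=\lceil256\,m^{-1}\log J\rceil .$$
Then $\varrho^n\le(1-m/32)^n\le\varepsilon^8$. The symbol $\mathsf P$ denotes bounds of the form $(A\kappa d)^C$, with $C$ independent of $A$. In particular, $n$, $1/m$ and $\log J$ are at most $\mathsf P$. Since $\varepsilon\le(e\kappa d)^{-A}$, we can choose $A$ so that
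$$\mathsf P\,\varepsilon^{1/4}\le1/8\tag{4.1}$$
for each of the finitely many such bounds below. The proof has four parts.

### Part 1: The visible chain

Run the proximal sampler from $X_0=0$:
$$Y_k=X_{k-1}+Z_k,\qquad X_k\sim\nu_{Y_k},\qquad 1\le k\le2n .$$
Draw an independent random grid of side $\varepsilon^3$. Let $\widehat X$ be the center of the cell containing $X_{2n}$.

A 1-strongly log-concave vector has mean squared distance at most $d$ from its mode. By Gaussian concentration, this distance exceeds $\sqrt d+t$ with probability at most $e^{-t^2/2}$. Moreover,
$$\|X_k\|\le\|X_{k-1}\|+\|Z_k\|+1+\|X_k-o(Y_k)\| .$$
It follows that $\mathbb E\|Y_k\|\le\mathsf P$. It also follows that the event
$$\max_k\big(\|X_k\|+\|Z_k\|\big)\le7n\big(\sqrt d+2\sqrt{\log J}\big)\tag{4.2}$$
fails with probability at most $4n\varepsilon^2$. By (2.3) and Jensen's inequality, once $A$ is fixed the visible chain has expected cost at most
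$$Cn\big[d^{1/3}\log^2(ed)+p_\star\big]\le C\kappa\,d^{1/3}p_\star^3 .\tag{4.3}$$

### Part 2: The hidden chain

Draw a point from a $\pi$-oracle. Apply confinement with $(W,\mu,z)=(U,m,0)$, and call the result $X_0'$. Given $X'_{k-1}$, put $y=Y_k$ and $y'=Y'_k=X'_{k-1}+Z_k$. The point $X'_k$ is built in three steps, which we call *pass $k$*.

1. Put $w_{2n}=X_k$. For $i=2n,\dots,1$, draw fresh $v_i\sim N(0,I_d)$ and $u_i\sim\operatorname{Unif}(0,1)$, and set
$$(w_{i-1},v_i^*,u_i^*)=\mathcal M_y(w_i,v_i,u_i).$$
2. Draw a fresh point from $\nu_{y'}$. Apply confinement with $(W,\mu,z)=(V_{y'},1,z(y'))$, and call the result $w'_0$.
3. For $i=1,\dots,2n$, let $w'_i$ be the first entry of $\mathcal M_{y'}(w'_{i-1},v_i^*,u_i^*)$. Put $X'_k=w'_{2n}$.

Finally, propose the center of the cell containing $X'_{2n}$, using the grid from Part 1. Accept or reject it by the Metropolis rule for $\pi$, and call the result $X^\circ$.

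We claim that
$$X^\circ\sim\pi .\tag{4.4}$$
Condition on $Z_k$ and on both chains through pass $k-1$. Then $X_k\sim\nu_y$, and step 1 is a composition of measure-preserving maps. The pairs $(v_i^*,u_i^*)$ are therefore independent with law $N(0,I_d)\otimes\operatorname{Unif}(0,1)$. They are also independent of $w'_0\sim\nu_{y'}$, so step 3 gives $X'_k\sim\nu_{y'}$. Thus $(X'_k)$ is a proximal sampler started from $\pi$. The last move preserves $\pi$, which proves (4.4).

### Part 3: A certificate of coalescence

Collect the auxiliary randomness of Part 2 in a *hidden list* of at most $\mathsf P$ independent uniforms. The list supplies the $v_i$, the $u_i$, the inputs of the confinement moves, and the final Metropolis uniform. Each Metropolis uniform is one minus an entry of the list. Each Gaussian coordinate is produced from two entries by the Box–Muller formula. Its absolute value is then at most $\sqrt{2\log(1/t)}$, where $t$ is the smallest entry of the list.

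The *certificate* is the intersection of three events.

- The bound (4.2) holds.
- The point $X_{2n}$ is at distance more than $\varepsilon^5$ from the boundary of its cell.
- Every entry of the hidden list is at least $\varepsilon^2$, and at most one entry is below $\varepsilon^{3/4}$.

A union bound shows that the certificate fails with probability at most
$$4n\varepsilon^2+2d\varepsilon^2+\mathsf P\varepsilon^2+\mathsf P\varepsilon^{3/2}\le\mathsf P\varepsilon^{3/2}.\tag{4.5}$$
The exponent must exceed one, because the hidden chain costs $\mathsf P/\varepsilon$. This is why one small entry is tolerated.

We now show that $X^\circ=\widehat X$ on the certificate.

First, all positions and velocities have norm at most $\mathsf P$. For $w_i$ and $v_i^*$, this follows from (4.2) and Lemma 3.6(2). Lemmas 3.3 and 3.6(2) then give $\|X'_0\|\le\mathsf P$ and $\|w'_i-o(y')\|\le\mathsf P$. The latter bound does not depend on $y'$. Hence $\|X'_k\|\le\|X'_{k-1}\|+\mathsf P$, and there are only $2n$ passes.

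Fix a pass. Since $\mathcal M_y$ is an involution, it sends $(w_{i-1},v_i^*,u_i^*)$ to a triple with first entry $w_i$. The sequences $(w_i)$ and $(w'_i)$ are thus driven forward by the same inputs. By (3.1), they make the same decision at step $i$ whenever
$$\big|\Delta_y(w_{i-1},v_i^*)-\Delta_{y'}(w'_{i-1},v_i^*)\big|<(1-u_i)/2 .\tag{4.6}$$

Call step $i$ *ordinary* if $1-u_i\ge\varepsilon^{3/4}$. In the whole construction, at most one step is not ordinary. By Lemma 3.6(3) and (4.1), all energy errors have absolute value at most $\varepsilon^{3/4}/8$. At an ordinary step, the backward move therefore accepts and (4.6) holds. So both sequences accept.

Put $D_k=\|X_k-X'_k\|$, so that $\|y-y'\|=D_{k-1}$ in pass $k$. Put
$$e_i=\big(\|w_i-w'_i\|-\varrho D_{k-1}\big)_+ .$$
By Lemma 3.6(1), an ordinary step multiplies this quantity by at most $1-m/32$. After any $n$ consecutive ordinary steps, it is at most $\mathsf P\varepsilon^8\le\varepsilon^7$. We claim that
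$$D_k\le\varrho D_{k-1}+\varepsilon^7\tag{4.7}$$
if all steps of pass $k$ are ordinary, or if $D_{k-1}\le\varepsilon^6$.

This is already proved when the last $n$ steps of the pass are ordinary. Otherwise, $D_{k-1}\le\varepsilon^6$ and the exceptional step has index $i>n$. Then $e_{i-1}\le\varepsilon^7$, so $\|w_{i-1}-w'_{i-1}\|\le2\varepsilon^6$. By Lemma 3.6(3), the left side of (4.6) is at most $\mathsf P\varepsilon^6<\varepsilon^2/2$. The two sequences again make the same decision, so $e_i\le e_{i-1}$. The remaining steps are ordinary, and (4.7) follows.

Either the first $n$ passes or the last $n$ passes contain only ordinary steps. At the end of these passes,
$$D_k\le\mathsf P\varepsilon^8+4\varepsilon^7/m\le\varepsilon^6 .$$
By (4.7), this bound persists through any remaining passes. Hence $X'_{2n}$ lies in the same cell as $X_{2n}$, and the final proposal is $\widehat X$. It changes $U$ by at most $\mathsf P\varepsilon^3<\varepsilon^2$, while its Metropolis uniform is at most $1-\varepsilon^2$. The proposal is accepted, so $X^\circ=\widehat X$.

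### Part 4: Completion of the proof

The algorithm is as follows.

1. Run the visible chain and draw the grid.
2. Draw only the two smallest values of the hidden list, by inversion. This takes a bounded number of operations.
3. If the certificate holds, return $\widehat X$.
4. Otherwise, complete the hidden list from its conditional law, compute the hidden chain, and return $X^\circ$.

In step 4, the two drawn values are placed at uniformly random positions. The other entries are independent and uniform above the larger of them.

The output is always $X^\circ$, so it has law $\pi$ by (4.4). Step 4 takes $8n^2J$ leapfrog steps. It also samples each $\nu_{Y'_k}$, at conditional expected cost at most $\mathsf P(1+\|Y'_k\|)$. Stationarity gives $\mathbb E\|Y'_k\|^2\le\mathsf P$. By (4.5) and Cauchy–Schwarz, step 4 contributes at most
$$\mathsf P\varepsilon^{3/2}J+\mathsf P\varepsilon^{3/4}\le1$$
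to the expected cost. The $\pi$-oracle is called at most once, with probability at most $\mathsf P\varepsilon^{3/2}\le1/2$. Lemma 3.1 removes it, and (4.3) gives the stated bound. ∎

# Appendices

## A Proof of Theorem 3.4

Assume $\delta\le0.01$, and allow a $\nu$-oracle for now. Put
$$g(x,\omega)=\mathbf 1_{\mathcal C}(\omega)\min\{1,e^{-\Delta(x,\omega)}\},\qquad b(\omega)=\int g(x,\omega)\,\nu(dx).$$

Given a trial with law $f\nu$, define its *reversal* as follows. Append a fresh draw from $\rho$ to the output, and apply $\Psi^{-1}$ to obtain $(x,\omega)$. Fail unless $\omega\in\mathcal C$. By (S1) and (S2), the reversal has law
$$\mathbf 1_{\mathcal C}(\omega)\,f(F(\omega))\,e^{-\Delta(x,\omega)}\,\Pi(dx,d\omega).\tag{A.1}$$
Without the factor $e^{-\Delta}$, this would be a product measure with first marginal proportional to $\nu$. On $\{\Delta\le1\}$, the factor can be removed by rejection. On $\{\Delta>1\}$ we will use (S5). That requires a bounded $f$ and a coin for a fixed multiple of $f$, so we first construct such an $f$.

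*Step 1: a square-integrable density.* Let trial $T_0$ draw $\omega\sim\rho$ and return $F(\omega)$ if $\omega\in\mathcal C$. Write $\Psi_1$ for the first entry of $\Psi$. For $\varphi\ge0$, conditions (S1)–(S3) and Cauchy–Schwarz give
$$\int_{\mathcal C}\varphi(F)\,d\rho\le\Big(\int\varphi(\Psi_1)^2e^{-\Delta}d\Pi\Big)^{1/2}\Big(\int\mathbf 1_{\mathcal C}e^{\Delta}d\Pi\Big)^{1/2}\le\sqrt3\,\|\varphi\|_{L^2(\nu)} .$$
Thus $T_0$ has law $f_0\nu$, with $\int f_0\,d\nu\ge0.98$ and $\int f_0^2\,d\nu\le3$. Put $q=\mathbf 1_{\mathcal C}\cdot(f_0\circ F)$. Then $\int q\,d\rho=\int f_0^2\,d\nu\le3$.

*Step 2: bounded densities.* Let $T_1$ be the reversal of $T_0$, with its output kept with probability $\min\{1,e^\Delta\}$. By (A.1), $T_1$ has law $qg\,\Pi$. Its marginals are $f_1\nu$ and $qb\,\rho$, where
$$f_1(x)=\int q(\omega)g(x,\omega)\,\rho(d\omega)\le3 .$$
Let $T_2$ run $T_1$ twice, independently. If the outputs are $(x,\omega)$ and $(\tilde x,\tilde\omega)$, it returns $x$ with probability $g(\tilde x,\omega)$. In all other cases it fails. Its law is $f_2\nu$, where
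$$f_2(x)=\int q(\omega)a(\omega)g(x,\omega)\,\rho(d\omega),\qquad a(\omega)=\int f_1(\tilde x)g(\tilde x,\omega)\,\nu(d\tilde x)\le3b(\omega).$$
The trials $T_0,T_1,T_2$ cost at most $CQ$ and use no oracle.

*Step 3: an $f_2(x)/9$-coin.* Fix $\omega$ with $b=b(\omega)>0$, and write $a=a(\omega)$. One oracle call gives a $b$-coin. One run of $T_1$ gives an $a$-coin, and hence an $a/9$-coin.

We use the two-coin method of Gonçalves, Łatuszyński and Roberts (2017). Repeatedly choose the $a/9$-coin or the $b$-coin with equal probability and flip it, until a flip returns one. This takes at most $2/b$ rounds in expectation. The last coin flipped is the $a/9$-coin with probability
$$r=\frac a{a+9b}\le\frac14 .$$
So we have an $r$-coin, and by (F) a $2r$-coin. Now
$$\frac a{9b}=\frac r{1-r}=\sum_{k\ge1}2^{-k}(2r)^k .$$
Choose $k\ge1$ with probability $2^{-k}$, and return one if $k$ flips of the $2r$-coin all return one. This is an $a/(9b)$-coin. By Wald's identity, it has expected cost at most $CQ/b$ and makes at most $C/b$ oracle calls in expectation.

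Given $x$, run $T_1$ and keep only $\omega$. Return one if $T_1$ succeeds and both an $a(\omega)/(9b(\omega))$-coin and a $g(x,\omega)$-coin return one. The probability of this is
$$\int qb\,\frac a{9b}\,g(x,\cdot)\,d\rho=\frac{f_2(x)}9 .$$
Since $\int_{\{b>0\}}qb\cdot b^{-1}d\rho\le3$, the expected cost is at most $CQ$ and the expected number of oracle calls is at most $C$. Both bounds are uniform in $x$.

*Step 4: one round of the sampler.* A round takes one of two branches.

- With probability $1/(1+9\delta)$, run the reversal of $T_2$. Keep its output $(x,\omega)$ with probability $e^{\Delta-1}\mathbf 1_{\{\Delta\le1\}}$.
- With probability $9\delta/(1+9\delta)$, run the trial in (S5). Keep its output $(x,\omega)$ with probability $e^{-1}f_2(F(\omega))/9$, using Step 3.

By (A.1) and (S5), the branches contribute the restrictions to $\{\Delta\le1\}$ and $\{\Delta>1\}$ of the same measure,
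$$\frac{\mathbf 1_{\mathcal C}(\omega)\,f_2(F(\omega))}{e(1+9\delta)}\,\nu(dx)\,\rho(d\omega).$$
Given that the round succeeds, $x$ therefore has law exactly $\nu$. The success probability is $\zeta_0/[e(1+9\delta)]$, where $\zeta_0=\int f_0f_2\,d\nu$.

*Step 5: the success probability.* Let $(x,\omega)$ and $(\tilde x,\tilde\omega)$ be independent with law $\Pi$. Then
$$\zeta_0=\mathbb E\big[f_0(x)\,q(\omega)\,q(\tilde\omega)\,g(x,\omega)\,g(\tilde x,\omega)\,g(\tilde x,\tilde\omega)\big].$$
From $0.98\le0.1+\sqrt{3\,\nu(f_0\ge0.1)}$ we get $\nu(f_0\ge0.1)\ge1/4$. By (S2) and (S5), $\Pi(g<1/e)\le0.02+\delta\le0.03$. Also,
$$\rho(\mathcal C\cap\{q<0.01\})=\int f_0\mathbf 1_{\{f_0<0.01\}}\,d\nu\le0.01 .$$
With probability at least $0.25-0.09-0.02$, all six factors are thus bounded below by universal constants. Hence $\zeta_0\ge c$.

Repeat rounds until one succeeds. By Wald's identity, the expected cost is at most $C(Q+\delta Q')$. Only the second branch uses the oracle, so the expected number of oracle calls is at most $C\delta$. Choose $\delta_0\le0.01$ so that this is at most $1/2$, and apply Lemma 3.1. ∎

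## B Proof of Proposition 3.5

The parameters in this appendix are unrelated to those of Section 4. Since $\pi$ denotes the target, we write $\tau=\arccos(-1)$. For a large universal $A$, put
$$\beta=A\log(ed),\qquad B=2\sqrt{d+\beta},\qquad M=\lceil\beta\rceil,\qquad n=\lceil A\beta B^{2/3}\rceil,$$
$$N=Mn,\qquad h=\frac\tau{4n},\qquad s=(Ad)^{-2}.$$
Until the last paragraph, the constants $C$ depend on neither $A$ nor $\lambda$. We fix $\lambda$ first and $A$ afterwards. Note that $N$, $B$ and $1/s$ are at most $(Ad)^C$. Any such bound, multiplied by $e^{-\beta/2}$, tends to zero as $A\to\infty$, uniformly in $d$.

### B.1 A randomized integrator

One step acts on $(x,v,p)\in\mathbb R^{3d}$ and depends on an angle $\theta\in(0,\tau)$. The energy is
$$H=V(x)+\tfrac12\|v\|^2+\tfrac12\|p\|^2 .$$
Introduce coordinates $(y,\zeta,p)$ by
$$y=x+hv,\qquad b=\nabla V(y),\qquad\zeta=hb-v .$$
This change of variables is a composition of shears and a sign change, so it preserves volume. Its inverse is $v=hb-\zeta$ and $x=y-h^2b+h\zeta$. In the new coordinates,
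$$H=R(\zeta)+\tfrac12\|\zeta\|^2+\tfrac12\|p\|^2+\tfrac12h^2\|b\|^2,$$
where
$$R(\zeta)=V(y-h^2b+h\zeta)-h\langle b,\zeta\rangle,\qquad\nabla R(\zeta)=h\big[\nabla V(y-h^2b+h\zeta)-\nabla V(y)\big].\tag{B.1}$$

Write $\zeta_t=\zeta\cos t+p\sin t$ and $p_t=p\cos t-\zeta\sin t$ for the rotation of $(\zeta,p)$ through the angle $t$. With $y$ held fixed, a step does the following.

1. Rotate through $\theta$.
2. Subtract $\tau q$ from the $p$-coordinate, where $q=\nabla R(\zeta_\theta)$.
3. Rotate through $\tau-\theta$.
4. Return to the coordinates $(x,v,p)$ and negate $v$.

Each operation preserves volume and has an explicit inverse. A step, its inverse and its energy error all have bounded cost. The new value of $\zeta$ is $\zeta^+=-\zeta-\tau q\sin\theta$, and
$$v^+=v-2h\nabla V(x+hv)-\tau q\sin\theta,\qquad x^+=x+hv+hv^+ .\tag{B.2}$$
Put $S(t)=\frac d{dt}R(\zeta_t)=\langle p_t,\nabla R(\zeta_t)\rangle$. Rotations preserve $\|\zeta\|^2+\|p\|^2$, so the energy error of the step is
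$$\Big[\int_0^\tau S(t)\,dt-\tau S(\theta)\Big]+\Big[R(\zeta^+)-R(-\zeta)+\tfrac12\tau^2\|q\|^2\Big].\tag{B.3}$$
The integral equals $R(-\zeta)-R(\zeta)$, so the first bracket can be computed at bounded cost. It has mean zero when $\theta$ is uniform.

A *block* consists of $n$ steps. The pair $(x,v)$ is carried from step to step, and each step has its own $p$ and $\theta$.

**Lemma B.1.** *If $\lambda$ is small enough and $A$ is large enough, the final position of a block is a $\frac12$-Lipschitz function of the initial position. If the initial velocity and all the vectors $p$ have norm at most $B$, then all positions and velocities in the block have norm at most $C(\|x\|+B)$. The final position then has norm at most $\|x\|/2+CB$.*

*Proof.* By (B.1),
$$q=h\big[h\zeta_\theta-h^2b+\nabla V_0(y-h^2b+h\zeta_\theta)-\nabla V_0(y)\big].$$
For fixed $p$ and $\theta$, this is $Ch(h+\lambda)$-Lipschitz in $(x,v)$. By (B.2), the step is therefore the rotation of $(x,v)$ through the angle $2h$, plus a $Ch(h+\lambda)$-Lipschitz map.

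Since $2hn=\tau/2$, a block is the quarter-turn $(x,v)\mapsto(v,-x)$ plus a map with Lipschitz constant at most
$$(1+Ch(h+\lambda))^n-1\le C(h+\lambda)\le\tfrac12 .$$
This proves the first claim. One step is $(1+Ch)$-Lipschitz, and it sends $(0,0)$ to a point of norm at most $ChB$. This proves the second claim. For the third, compare with the block started at $x=0$. ∎

### B.2 The map and its coalescence

The noise $\omega$ has the following independent components:

- a pair $(G,u)$ for a confinement move;
- standard Gaussian vectors $v_1,\dots,v_M$ and $p_1,\dots,p_N$;
- angles $\theta_1,\dots,\theta_N$, uniform on $(0,\tau)$;
- a shift $r$, uniform on $I_s$.

The map $\Psi$ applies confinement with $(W,\mu,z)=(V,\frac12,0)$, then $M$ blocks, and then rounding. Block $i$ starts with velocity $v_i$. Every move overwrites the variables it uses with their new values, so $\Psi$ is a bijection.

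Let $\Delta$ be the sum of the $N$ energy errors (B.3) and the change in $V$ caused by rounding. Confinement preserves $\Pi$, and all other moves preserve volume. This gives (S1).

Let $\mathcal B$ be the event that $G$ and all $v_i,p_j$ have norm at most $B$. Since $B\ge\sqrt d+\sqrt{2\beta}$,
$$\rho(\mathcal B^c)\le(1+M+N)e^{-\beta}\le0.01 .$$
On $\mathcal B$, Lemmas 3.3 and B.1 bound all positions and velocities after confinement by $CB$, for every initial $x$.

Let $\bar x(\omega)$ be the position obtained by running the $M$ blocks from the origin, and let $F(\omega)$ be the center of its cell. Let $\mathcal C$ be the event that $\mathcal B$ holds and $\bar x$ is at distance more than $s/(200d)$ from the boundary of its cell. Then $\rho(\mathcal C)\ge0.98$. On $\mathcal C$, and for every initial $x$, the position before rounding is within
$$CB\,2^{-M}\le s/(200d)$$
of $\bar x$. It is therefore rounded to $F(\omega)$, which proves (S2). Condition (S4) holds with $Q=CN$.

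### B.3 The energy error

We work under $\Pi$ and on the event $\mathcal B$. By (B.1), $\|\nabla R(z)\|\le2h^2(\|z\|+h\|b\|)$. Hence there is a universal $C_1\ge1$ such that
$$\sigma=C_1h^2B$$
bounds $\|\nabla R\|$, in every step, on the curve $(\zeta_t)$ and on the segment from $-\zeta$ to $\zeta^+$. For large $A$,
$$N\sigma^2\le\frac{CMB^2}{n^3}\le2^{-16}\beta^{-2},\qquad\text{and hence}\qquad\sigma^2\le2^{-16}\beta^{-3}.\tag{B.4}$$

Let $S_j$ be the function $S$ in step $j$, and let $\eta_j=\eta_j(\theta_j)$ be the first bracket in (B.3). Put $\Lambda_j=\eta_1+\dots+\eta_j$. Let $\mathcal F_j$ be generated by $x$ and all the noise except $\theta_{j+1},\dots,\theta_N$. Then $\mathcal B\in\mathcal F_0$, the function $S_j$ is $\mathcal F_{j-1}$-measurable, and $\eta_j$ has conditional mean zero given $\mathcal F_{j-1}$.

The second bracket in (B.3) has absolute value at most $9\sigma^2$. Rounding changes $V$ by at most $CBs\sqrt d\le1/4$. Therefore
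$$|\Delta-\Lambda_N|\le1/2\qquad\text{on }\mathcal B.\tag{B.5}$$

Each $S_j$ is $CB\sigma$-Lipschitz. We can thus fix a grid $\Theta=\{i\tau/K:0\le i<K\}$ with $K\le CB$, such that $S_j$ varies by at most $\sigma$ on each interval of length $\tau/K$.

Let $t\ge1$. Call step $j$ *regular* if $|S_j|\le\sigma\sqrt{8\beta t}$ on $\Theta$. This event belongs to $\mathcal F_{j-1}$. At a regular step,
$$\sup_{[0,\tau]}|S_j|\le4\sigma\sqrt{\beta t},\qquad\sup_{[0,\tau]}|\eta_j|\le32\sigma\sqrt{\beta t}.\tag{B.6}$$

We classify paths by the first of two things that can go wrong.

- Let $E_0$ be the event that $\mathcal B$ holds and, for some $j$, steps $1,\dots,j$ are regular and $\Lambda_j>t/2$.
- For $j\le N$ and $\phi\in\Theta$, let $E_{j,\phi}$ be the event that $\mathcal B$ holds, every step $i<j$ is regular with $\Lambda_i\le t/2$, and $\phi$ is the smallest grid angle with $|S_j(\phi)|>\sigma\sqrt{8\beta t}$.

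These $1+NK$ events are disjoint. By (B.5), they cover $\mathcal B\cap\{\Delta>t\}$. Membership in any one of them can be tested at cost $CNK$.

**Lemma B.2.** *Each of these events $E$ satisfies $\Pi(E)\le e^{-\beta t}$. When $t=1$, there is a trial with law $e^\beta\mathbf 1_E\Pi$. It has expected cost at most $CNK$ and makes one call to a $\nu$-oracle.*

*Proof.* For the second assertion, it suffices to sample a distribution whose density $D$ with respect to $\Pi$ is computable and at least $e^\beta$ on $E$. One then keeps the sample with probability $e^\beta\mathbf 1_E/D$.

*The event $E_0$.* On $\mathcal B$, stop $(\Lambda_j)$ just before the first irregular step or just after it first exceeds $t/2$, whichever comes first. Off $\mathcal B$, stop it at time zero. Azuma's inequality, (B.4) and (B.6) give
$$\Pi(E_0)\le\exp\Big(-\frac{t^2/4}{2N\cdot2^{10}\sigma^2\beta t}\Big)\le e^{-\beta t}.$$

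Now let $t=1$. Draw $x$ from the oracle, and draw all noise other than the angles as usual. For each step up to the stopping time, draw $\theta_j$ with density $1+4\beta\eta_j(\cdot)$ relative to the uniform law. Draw the later angles uniformly. By (B.4) and (B.6), $|4\beta\eta_j|\le1/2$. Rejection sampling therefore produces each angle at bounded expected cost.

The resulting density is $D=\prod_j(1+4\beta\eta_j)$, with the product taken up to the stopping time. Since $\log(1+z)\ge z-z^2$ for $|z|\le1/2$, on $E_0$ we have
$$\log D\ge2\beta-2^{14}N\sigma^2\beta^3\ge\beta .$$

*The events $E_{j,\phi}$.* Define a bijection $T$ of $\mathbb R^d\times\Omega$ as follows. Apply confinement and the first $j-1$ steps. In the coordinates $(y,\zeta,p)$ of step $j$, rotate through $\phi$, and then return to the coordinates $(x,v,p)$. Let $\Delta'$ be the total energy error of these operations. As with (S1), the image of $\Pi$ under $T^{-1}$ is $e^{-\Delta'}\Pi$.

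On $E_{j,\phi}$, the minimality of $\phi$ gives $|S_j|\le4\sigma\sqrt{\beta t}$ on $(0,\phi]$. Consequently,
$$\Delta'\le\Lambda_{j-1}+9N\sigma^2+\int_0^\phi S_j\le\frac t2+9N\sigma^2+4\tau\sigma\sqrt{\beta t}\le t .\tag{B.7}$$

Let $(x,v,p)$ denote the position, the velocity of the current block, and the vector of step $j$, all after applying $T$. By (B.1),
$$S_j(\phi)=\langle p,q\rangle,\qquad q=h[\nabla V(x)-\nabla V(x+hv)].$$
On $T(E_{j,\phi})$ we have $\|q\|\le\sigma$. Thus $T(E_{j,\phi})$ is contained in
$$\mathcal G=\big\{|\langle p,q\rangle|>\sqrt{8\beta t}\,\|q\|\big\}.$$
Under $\Pi$, the vector $p$ is standard Gaussian and independent of $q$, so $\Pi(\mathcal G)\le2e^{-4\beta t}$. With (B.7), this gives
$$\Pi(E_{j,\phi})\le e^t\,\Pi(\mathcal G)\le e^{-\beta t}.$$

Now let $t=1$. Draw a point from $\Pi$, using the oracle. If $q\ne0$, add $\pm\sqrt{8\beta}\,q/\|q\|$ to $p$, with a fair random sign. Where $q\neq0$, the resulting law has density
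$$D_0=e^{-4\beta}\cosh\big(\sqrt{8\beta}\,\langle p,q\rangle/\|q\|\big)$$
with respect to $\Pi$. On $\mathcal G$ we have $D_0\ge e^{4\beta}/2$. Applying $T^{-1}$ gives the density $D=(D_0\circ T)e^{-\Delta'}$. By (B.7), $D\ge e^{4\beta-1}/2\ge e^\beta$ on $E_{j,\phi}$. ∎

### B.4 Proving Proposition 3.5

It remains to verify (S3) and (S5). Put $\delta=(1+NK)e^{-\beta}$ and take $t=1$. Choose one of the $1+NK$ events uniformly, and run its trial from Lemma B.2. Keep the output only if $\omega\in\mathcal C$ and $\Delta>1$. The events are disjoint and cover $\mathcal C\cap\{\Delta>1\}$, so the law of this trial is $\delta^{-1}\mathbf 1_{\mathcal C}\mathbf 1_{\{\Delta>1\}}\Pi$. This is (S5), with $Q'=CNK$. For large $A$, we have $\delta\le\delta_0$ and $\delta Q'\le1$.

Lemma B.2 also gives $\Pi(\mathcal C\cap\{\Delta>t\})\le(1+NK)e^{-\beta t}$ for all $t\ge1$. Hence
$$\int\mathbf 1_{\mathcal C}e^\Delta\,d\Pi\le e+(1+NK)\int_1^\infty e^{t-\beta t}\,dt=e+\frac{e\,\delta}{\beta-1}\le3,$$
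which is (S3).

Finally, with $A$ fixed, $Q=CN\le Cd^{1/3}\log^2(ed)$. ∎
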